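\documentclass[12pt]{amsart}

\usepackage{amsthm, amsmath, amssymb}
\usepackage{microtype}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\PG}{PG}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\del}{\setminus}

\title[Computing girth in minor-closed classes]{Computing girth in minor-closed classes of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{05B35, 94B05, 90C27}
\keywords{matroid minors, linear codes, girth, deterministic algorithm, VC-dimension}

\begin{document}

\begin{abstract}
We show that girth can be computed in deterministic polynomial time in every
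proper minor-closed class of binary matroids, as conjectured by Geelen,
Gerards, and Whittle. The result extends to all finite fields, and the proof
does not use the structure theory of matroid minors.
\end{abstract}

\maketitle

\section{Introduction}
The {\em girth} of a matroid is the least size of a dependent set (or $\infty$
if there is none), and its {\em cogirth} is the girth of the dual. When the
elements have non-negative weights $w$, the least weight of a dependent set is
the {\em $w$-girth}. Throughout, $\bF$ is a fixed finite field of order $q$ and
characteristic $p$. We call a minor-closed class of $\bF$-representable
matroids {\em proper} if it omits some $\GF(p)$-representable matroid. Over a
prime field this is the usual meaning of the word. Our main result is the
following.

\begin{theorem}\label{thm:main}
Let $\cM$ be a proper minor-closed class of $\bF$-representable matroids and
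let $\alpha$ be a positive integer. There is a deterministic polynomial-time
algorithm that, given a matrix $A$ over $\bF$ with $M(A)\in\cM$ and positive
rational weights $w$, computes the $w$-girth $d$ of $M(A)$ and lists all
vectors in the kernel of $A$ whose support has weight at most $\alpha d$.
\end{theorem}

Computing girth is $\mathcal{NP}$-hard for $\GF(p)$-representable
matroids~\cite{Vardy,ChengWan}. So, unless $\mathcal P=\mathcal{NP}$,
Theorem~\ref{thm:main} covers every minor-closed class of $\bF$-representable
matroids in which girth can be computed in polynomial time. The duals of the
members of a proper class form a proper class, so the theorem also applies to
cogirth.

We prove two further results.

\begin{theorem}\label{thm:count}
For each proper minor-closed class $\cM$ of $\bF$-representable matroids there
is a positive integer $\mu$ with the following property. If $M(A)\in\cM$ has at
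most $n$ elements, where $n\ge2$, and has $w$-girth at least $d>0$, then, for
each real $\alpha\ge1$, at most $n^{\mu\alpha}$ vectors in the kernel of $A$
have support of weight at most $\alpha d$.
\end{theorem}

\begin{theorem}\label{thm:perturb}
For each proper minor-closed class $\cM$ of $\bF$-representable matroids there
are a constant $c$ and a deterministic algorithm that, given
$A,P\in\bF^{r\times n}$ where $M(A)\in\cM$ and $P$ has rank $t$, computes the
girth and the cogirth of $M(A+P)$ in time $q^{O(q^t)}(rn)^c$.
\end{theorem}

\subsection*{Codewords}
Let $A\in\bF^{r\times E}$ and $M=M(A)$. The kernel $\cC$ of $A$ is a
{\em code}, its members are {\em codewords}, and $|E|$ is its {\em length}.
The girth of $M$ is the least size of the support of a non-zero codeword, and
we also call it the girth of $\cC$.

In set-theoretic expressions a vector stands for its support. Thus $|x|$ is the
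number of non-zero entries of $x$, called its {\em size}, and $w(x)$ is the
weight of its support. The {\em trace} $x[U]$ is the vector that agrees with
$x$ on $U$ and is zero elsewhere, and we write $x\del U$ for $x[E\del U]$. The
codes
$$\cC|U=\{x\in\cC : x\subseteq U\}\quad\mbox{and}\quad
\cC/U=\{x\del U : x\in\cC\}$$
correspond to the minors $M|U$ and $M/U$. The {\em syndrome} of a vector
$x\in\bF^E$ is $Ax$.

\subsection*{Motivation}
Geelen, Gerards, and Whittle~\cite{GGW} conjectured that girth can be computed
in polynomial time in each proper minor-closed class of binary matroids. They
also announced that the highly connected members of such a class are, up to
duality, low-rank perturbations of graphic matroids. Geelen and
Kapadia~\cite{GK} then found randomized algorithms for the girth and the
cogirth of these perturbations. This left two obstacles to the conjecture: the
assumption of high connectivity and the use of randomness.
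Theorem~\ref{thm:main} removes both. With $\cM$ the class of graphic matroids,
Theorem~\ref{thm:perturb} gives deterministic versions of the two main theorems
of~\cite{GK}, again with an exponent that does not depend on $t$.

\subsection*{Related work}
N\"agele, Sudakov, and Zenklusen~\cite{NSZ} solved the $t$-set even-cut problem
of~\cite{GK} deterministically. Cong, Xu, and Zhao~\cite{CXZ} computed the
cogirth of a rank-$t$ perturbation of a graphic matroid deterministically in
time $2^{O(t^2)}n^{O(1)}$, which for that case is a better dependence on $t$
than ours. We know of no earlier deterministic polynomial-time algorithm for
the girth of these matroids for general fixed $t$.

Gurjar and Vishnoi~\cite{GV} studied the number of near-minimum circuits in
regular matroids, and asked about other minor-closed classes. For regular
matroids a bound of $n^{O(\alpha)}$ was proved by Chandrasekaran, Chekuri, and
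Zhu~\cite{CCZ} and, with exponent $2\alpha$, by Streit~\cite{Streit}; both
proofs use Seymour's decomposition theorem. The authors of~\cite{CCZ} find
short circuits by deleting elements at random. They remark that this works for
perturbations of regular matroids too, and ask whether it works in every proper
minor-closed class of binary matroids. Section~\ref{sec:count} shows that it
does.

\subsection*{This paper}
Davies, Hatzel, Knauer, McCarty, and Ueckerdt~\cite{DHKMU} observed that the
Growth Rate Theorem bounds the number of traces of the fundamental circuits of
a basis. Starting from this, we show in Section~\ref{sec:traces} that the
family of {\em all} near-minimum codewords has bounded VC-dimension.
Theorem~\ref{thm:count} and a randomized algorithm follow in
Section~\ref{sec:count}.

The rest of the paper removes the randomness. In a graph of girth $d$, every
circuit contains a path with about $d/2$ edges, and there are only polynomially
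many such paths. Section~\ref{sec:fragments} proves a substitute for this fact.
Section~\ref{sec:log} uses it to solve instances of logarithmic girth, and
Sections~\ref{sec:split} and~\ref{sec:girth} reduce the general problem to
these.

\subsection*{Running time}
Our exponents are very large, and the algorithms of~\cite{GK} are much faster
where they apply. The exponent in Theorem~\ref{thm:main} depends on $\cM$, and
we do not know whether this is necessary. Our method bypasses the parity
matching problem of~\cite{GK} and does not solve it.

\section{Traces of short codewords}\label{sec:traces}

Fix an integer $\tau\ge3$. We call an $\bF$-representable matroid, or a
corresponding code, {\em tame} if the matroid has no $\PG(\tau-1,p)$-minor.
For suitable $\tau$, all members of a given proper minor-closed class are tame,
so it suffices to prove our theorems for tame matroids. Constants, including
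those implicit in $O(\cdot)$, may depend on $q$ and $\tau$. All weights are
non-negative.

Minors of tame matroids are tame. Repeating a coordinate of a code is a series
extension of its matroid; since $\PG(\tau-1,p)$ is cosimple, this also
preserves tameness.

The one deep result that we use is the following part of the Growth Rate
Theorem of Geelen, Kung, and Whittle~\cite{GKW}.

\begin{theorem}\label{thm:growth}
Let $\cM$ be a minor-closed class of matroids. Either the simple rank-$r$
members of $\cM$ have $O(r^2)$ elements, or $\cM$ contains all matroids
representable over some finite field, or $\cM$ contains all simple rank-$2$
matroids.
\end{theorem}

The first outcome holds for the class of tame matroids and for the class of
their duals. Hence there is a constant $\gamma$ such that:
\begin{itemize}
\item[(G)] if a matrix over $\bF$ of rank at most $r$ represents a tame matroid
or the dual of one, then it has at most $\gamma(r+1)^2$ distinct columns.
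\end{itemize}

The next lemma is a weighted form of the argument in~\cite{DHKMU}. The sampling
step is Dudley's~\cite{Dudley}.

\begin{lemma}\label{lem:dim}
Let $\cC\subseteq\bF^E$ be a tame code with $w$-girth at least $d>0$. If
$\beta\ge1$ and $w(E)\le\beta d$, then $\dim\cC=O(\beta^3)$.
\end{lemma}

\begin{proof}
Let $k=\dim\cC$; we may assume that $k\ge2$. Let $B$ be a basis of the matroid
$M$ of $\cC$. For each of the $k$ elements $e\notin B$, let $z_e$ be the
codeword supported in $B\cup\{e\}$ whose entry at $e$ is $1$.

Sample $j=\lceil2\beta\ln k\rceil$ elements independently, with probabilities
proportional to $w$. For $e\ne f$, the sample misses the support of $z_e-z_f$
with probability at most $(1-1/\beta)^j\le k^{-2}$. So there is a set $X$ with
$|X|\le j$ for which the $k$ traces $z_e[X]$ are distinct.

For $e\notin X$, the trace $z_e[X]$ is determined by column $e$ of the standard
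representation of $M/(B\del X)$ with respect to the basis $B\cap X$. By~(G),
$$k\le j+\gamma(j+1)^2=O(\beta^2\ln^2k),$$
and hence $k=O(\beta^3)$.
\end{proof}

A family of sets {\em shatters} a set $X$ if every subset of $X$ is the
intersection of $X$ with a member of the family. The {\em VC-dimension} is the
largest size of a shattered set. By the Sauer--Shelah
Lemma~\cite{Sauer,Shelah}, a family of VC-dimension $v$ has at most
$(|X|+1)^v$ distinct intersections with any set $X$. The next proof passes to
the dual set system, as in Assouad~\cite{Assouad}.

\begin{theorem}\label{thm:traces}
There is a constant $\kappa$ with the following property. Let
$\cC\subseteq\bF^E$ be a tame code with $w$-girth at least $d>0$, let
$\alpha\ge2$, and let $X\subseteq E$. Then the codewords of weight at most
$\alpha d$ have at most $(|X|+1)^{\alpha^\kappa}$ distinct traces on $X$.
\end{theorem}

\begin{proof}
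Associate with each codeword $x$ of weight at most $\alpha d$ the set
$\hat x=\{(e,x(e)) : e\in E\}$. Suppose that these sets shatter a subset of
$E\times\bF$ of size $2^m$, where $m\ge1$, and index its elements by the
subsets of $\{1,\ldots,m\}$. Then there are codewords $x_1,\ldots,x_m$ of
weight at most $\alpha d$ such that the element indexed by $I$ lies in
$\hat x_i$ exactly when $i\in I$. It follows that the tuple
$(x_1(e),\ldots,x_m(e))$ takes at least $2^m/q$ values as $e$ ranges over $E$.

Let $U=x_1\cup\cdots\cup x_m$. Since $w(U)\le m\alpha d$, Lemma~\ref{lem:dim}
gives $\dim(\cC|U)=O((m\alpha)^3)$. A matrix whose rows form a basis of $\cC|U$
represents the dual of a tame matroid, so it has $O((m\alpha)^6)$ distinct
columns by~(G). For $e\in U$ the tuple above is determined by column $e$, and
for $e\notin U$ it is zero. Therefore $2^m=O((m\alpha)^6)$, which gives
$2^m=O(\alpha^7)$.

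So the sets $\hat x$ have VC-dimension $O(\alpha^7)$. The result follows on
applying the Sauer--Shelah Lemma to $X\times\bF$.
\end{proof}

\section{Counting short codewords}\label{sec:count}

The following lemma was proved for regular matroids in~\cite{CCZ}. We obtain it
by repeatedly doubling the girth, a device familiar from the work of Fenner,
Gurjar, and Thierauf~\cite{FGT}.

\begin{lemma}\label{lem:deletion}
There is a constant $\lambda$ with the following property. Let
$\cC\subseteq\bF^E$ be a tame code of length at most $n$, where $n\ge2$, with
$w$-girth at least $d>0$. Let $I$ contain each $e\in E$ independently with
probability $n^{-\lambda w(e)/d}$. Then $\cC|I=\{0\}$ with probability at least
$\frac12$.
\end{lemma}

\begin{proof}
Replacing $w(e)$ by $\min(w(e),d)$ keeps the $w$-girth at least $d$ and can
only increase the probabilities, so we may assume that $w(E)\le nd$. Let
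$\ell=\lceil\log_2n\rceil$. Choose independent random sets
$I_0,\ldots,I_\ell$, where $I_i$ contains each element $e$ independently with
probability $n^{-\lambda w(e)/(2^{i+1}d)}$. Their intersection contains $e$
with at least the probability that $I$ does, so it suffices to prove the result
for this intersection.

Suppose that $\cC|(I_0\cap\cdots\cap I_{i-1})$ has $w$-girth at least $2^id$;
this holds for $i=0$. By Theorem~\ref{thm:traces}, this code has at most
$(n+1)^{2^\kappa}$ non-zero words of weight at most $2^{i+1}d$, and each is
contained in $I_i$ with probability at most $n^{-\lambda/2}$. So, except with
probability at most $(\ell+1)(n+1)^{2^\kappa}n^{-\lambda/2}$, the final code
has $w$-girth at least $2^{\ell+1}d>w(E)$, and is therefore $\{0\}$. For large
$\lambda$ the exceptional probability is at most $\frac12$.
\end{proof}

The first consequence is a logarithmic bound on girth. Nelson and van
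Zwam~\cite{NvZ} proved bounds of this kind for perturbations of frame matroids
and their duals.

\begin{lemma}\label{lem:moore}
With the hypotheses of Lemma~\ref{lem:deletion}, we have
$\dim\cC\le2\lambda w(E)\ln n/d$.
\end{lemma}

\begin{proof}
The expected size of $E\del I$ is at most $\lambda w(E)\ln n/d$, and
$|E\del I|\ge\dim\cC$ whenever $\cC|I=\{0\}$.
\end{proof}

We pass from random deletion to counting as in~\cite{CCZ}.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $I$ be as in Lemma~\ref{lem:deletion}, let $\nu=4\lambda\alpha\ln n$, and
let $x$ be a codeword of weight at most $\alpha d$. The expected size of
$x\del I$ is at most $\nu/4$. So, with probability at least $\frac14$, both
$\cC|I=\{0\}$ and $|x\del I|\le\nu$, and then $\dim(\cC|(I\cup x))\le\nu$. The
distribution of $I\cup x$ is that of $I$ conditioned on $x\subseteq I$. Hence
$${\bf Prob}[x\subseteq I\mbox{ and }\dim(\cC|I)\le\nu]\ge\tfrac14n^{-\lambda\alpha}.$$
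For each value of $I$ this event holds for at most $q^\nu$ codewords $x$. So
the number of codewords of weight at most $\alpha d$ is at most
$4n^{\lambda\alpha}q^\nu=n^{O(\alpha)}$.
\end{proof}

This proof contains a randomized polynomial-time algorithm for girth: for each
possible $d$, sample $I$ polynomially many times, and search $\cC|I$ whenever
its dimension is at most $4\lambda\ln n$.

\section{Fragments of codewords}\label{sec:fragments}

A single doubling of the girth can be derandomized by trying polynomially many
sets, but we can afford to do this only a bounded number of times. So we need
to multiply the girth by a large factor $\alpha$ in one step. There may be
$n^{\Omega(\alpha)}$ codewords to destroy. The next theorem shows that it is
enough to destroy a much smaller family of sets. The point is that $\rho$ and
the exponent of $n$ do not depend on $\alpha$.

\begin{theorem}\label{thm:fragments}
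There are a constant $\rho>0$ and a positive integer $K$ with the following
property. Let $\cC\subseteq\bF^E$ be a tame code of length at most $n$, where
$n\ge2$, with girth at least $d\ge1$. Let $\alpha\ge2$ and $D=\alpha d$. Then
there is a family $\cF$ of at most $n^KD^{\alpha^K}$ subsets of $E$, each of
size at least $\rho d$, such that every non-zero codeword of size at most $D$
contains a member of $\cF$.
\end{theorem}

The algorithm uses only the existence of $\cF$. The proof occupies the rest of
this section.

Fix a positive integer $k$ with $(k+1)^{12^\kappa}<2^k$, and set
$$\rho=\frac1{16k2^k},\qquad \epsilon=\frac1{(2k+4)2^k},$$
$$\eta=\frac{\rho d}{2\alpha},\qquad s=\frac{\eta}{14\cdot2^k},\qquad u=2^{k+2}D.$$
Note that $s\le\eta\le d/16$, that $s/\epsilon\le d/8$, and that
$D/s=O(\alpha^2)$.

We call a quantity {\em moderate} if it is at most $D^{\alpha^{O(1)}}$.
Constants are moderate. So are the sum and the product of two moderate
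quantities, and so is a moderate quantity raised to a power $\alpha^{O(1)}$. By
Theorem~\ref{thm:traces}, there is a moderate $\Lambda$ such that:
\begin{itemize}
\item[(T)] the codewords of size at most $u+D$ have at most $\Lambda$ traces on
any set of size at most $u+D$.
\end{itemize}
The same bound holds for the vectors of size at most $D$ with a given syndrome,
since any two of them differ by a codeword of size at most $2D$.

\subsection*{Flexible syndromes}
A vector $y$ {\em touches} a set $U$ if either
\begin{enumerate}
\item[(i)] $|y\cap U|>s$, or
\item[(ii)] some codeword $z\subseteq y\cup U$ has $|z\del U|>s$ and
$|y\del(U\cup z)|>s$.
\end{enumerate}
A syndrome $v$ is {\em flexible} if there is a probability distribution
$\pi_v$, on the vectors of size at most $D$ with syndrome $v$, under which each
set of size at most $u$ is touched with probability at most $\epsilon$. We fix
one such distribution for each flexible $v$. The zero vector touches no set, so
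the zero syndrome is flexible. (In a graph, the example to keep in mind is a
pair of vertices joined by many well-separated short paths.)

If $x$ has a flexible syndrome $v$, let $H(x)$ be the set of elements that lie
in the support of a sample from $\pi_v$ with probability at least $2\epsilon$.

\begin{lemma}\label{lem:flexible}
Let $x$ be a vector of size at most $D$ with a flexible syndrome. Then
$|H(x)|\le d/8$. Moreover, for each set $U$ of size at most $u$, there is a
codeword of size at most $2D$ that differs from $x$ in at most $s$ coordinates
of $U$.
\end{lemma}

\begin{proof}
Let $v$ be the syndrome of $x$ and sample $y$ from $\pi_v$. If
$|H(x)|>s/\epsilon$, choose $U\subseteq H(x)$ of size
$\lfloor s/\epsilon\rfloor+1\le u$. The expected size of $y\cap U$ is at least
$2\epsilon|U|$ and at most $s+\epsilon|U|$, which is a contradiction. So
$|H(x)|\le s/\epsilon\le d/8$. For the second statement take $x-y$, for a
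sample $y$ that does not touch the given set.
\end{proof}

A vector $y$ is {\em rigid} if $|y|\le D$ and no vector $y'\subseteq y$ with
$|y'|\ge d/4$ has a flexible syndrome. Any vector whose support is contained in
that of a rigid vector is rigid.

\begin{lemma}\label{lem:rigid}
There is a moderate $N\ge1$ such that at most $N$ rigid vectors have any given
syndrome.
\end{lemma}

\begin{proof}
Let $\Gamma=2D\Lambda^2/\epsilon$. We show, by induction on $j$, that at most
$\Gamma^{\max(0,\,j/s-1)}$ rigid vectors of size $j$ have a given syndrome $v$.
We can then take $N=(D+1)\Gamma^{D/s}$.

If $j<d/2$, there is at most one such vector, since the girth is at least $d$.
So suppose that $j\ge d/2\ge2s$ and that such a vector exists. Then $v$ is not
flexible. Considering the uniform distribution on the vectors that we are
counting, we obtain a set $U$ of size at most $u$ that is touched by more than
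an $\epsilon$ fraction of them. We count those vectors $y$ that touch $U$.

Suppose that (i) holds. There are at most $\Lambda$ choices for $y[U]$. Each
determines the syndrome and the size of the rigid vector $y\del U$, and this
size is less than $j-s$. So there are at most $\Lambda\Gamma^{j/s-2}$ choices
for $y$.

Suppose that (ii) holds, with codeword $z$. Let $j_1=|z\del U|$ and
$j_2=|y\del(U\cup z)|$. Both exceed $s$, and $j_1+j_2\le j$. There are at most
$D$ choices for $j_1$ and at most $\Lambda$ for $z[U]$. The latter determines
the syndrome of the rigid vector $z\del U$, for which there are then at most
$\Gamma^{j_1/s-1}$ choices. Given $z$, there are at most $\Lambda$ choices for
$y[U\cup z]$. This determines the size and the syndrome of the rigid vector
$y\del(U\cup z)$, for which there are at most $\Gamma^{j_2/s-1}$ choices. So
there are at most $D\Lambda^2\Gamma^{j/s-2}$ choices for $y$.

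In total, the number of rigid vectors of size $j$ with syndrome $v$ is at most
$2D\Lambda^2\Gamma^{j/s-2}/\epsilon=\Gamma^{j/s-1}$.
\end{proof}

A vector $x$ is {\em reduced} if
\begin{itemize}
\item $x$ has a flexible syndrome and $d/4\le|x|\le D$, and
\item no vector $x'$ with a flexible syndrome has $d/4\le|x'|\le|x|/2$ and
$|x'\del x|\le\eta$.
\end{itemize}

\begin{lemma}\label{lem:reduced}
For each non-zero codeword $c$ of size at most $D$, there is a reduced vector
$x$ with $|x\del c|\le\rho d$.
\end{lemma}

\begin{proof}
The vector $x=c$ satisfies the first condition. While some $x'$ violates the
second, replace $x$ by $x'$. This happens at most $\log_2(4\alpha)\le2\alpha$
times, so at the end $|x\del c|\le2\alpha\eta=\rho d$.
\end{proof}

\subsection*{Sunflowers}
We associate a set $W(S)$ of moderate size with each set $S\subseteq E$ of size
at most $k$. The construction is an approximate version of the proof of the
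Sunflower Lemma of Erd\H os and Rado~\cite{ER}.

Let $m=\lceil\Lambda N/\epsilon\rceil$. For $J\subseteq E$, let $\cR(S,J)$ be
the set of reduced vectors $x$ with $S\subseteq x\del H(x)$ and
$|J\del x|\le s$. Fix a subset $\cS(S,J)$ of $\cR(S,J)$ that is maximal subject
to having at most $m$ members and satisfying
\begin{equation}\label{eq:sunflower}
|(x'\cap x'')\del J|\le4s\quad\mbox{for all distinct }x',x''\in\cS(S,J).
\end{equation}
Let $\cJ(S)$ be the smallest family of sets that contains $\emptyset$ and obeys
the following rule: if $J\in\cJ(S)$, $x'\in\cS(S,J)$, and $z$ is a codeword of
size at most $2D$ with $|z\cap x'|>|J|+s$, then $z\cap x'\in\cJ(S)$.

By (T), the rule produces at most $m\Lambda$ sets from each $J$. All of the
sets have size at most $D$, so each is reached from $\emptyset$ in at most
$D/s$ steps. Hence $|\cJ(S)|\le(m\Lambda+1)^{D/s}$, which is moderate.
Therefore the set
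$$W(S)=S\cup\bigcup_{J\in\cJ(S)}\ \bigcup_{x'\in\cS(S,J)}\bigl(x'\cup H(x')\bigr)$$
has moderate size.

\begin{lemma}\label{lem:capture}
For each reduced vector $x$ there is a set $S$ with $|S|\le k$ and
$|x\cap W(S)|\ge2\rho d$.
\end{lemma}

\begin{proof}
Suppose otherwise. We will find $2^k$ codewords that have distinct traces on a
$k$-element set and that are near-minimum for a new weighting of a restriction
of $\cC$. This will contradict Theorem~\ref{thm:traces}.

\begin{claim}\label{cl:free}
There is a $k$-element set $X\subseteq x\del H(x)$ such that $X\cap W(S)=S$ for
each $S\subseteq X$.
\end{claim}

\begin{proof}[Proof of claim]
Choose $e_1,\ldots,e_k$ independently and uniformly from $x\del H(x)$, which
has at least $d/8$ elements. If $I\subseteq\{1,\ldots,k\}$ and $i\notin I$,
then $e_i\in W(\{e_j:j\in I\})$ with probability less than $16\rho=1/(k2^k)$.
So for some choice none of these events occurs. Since $S\subseteq W(S)$ for all
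$S$, the chosen elements are distinct and form the required set.
\end{proof}

For each $S\subseteq X$, let $J_S$ be a largest member of $\cJ(S)$ with
$|J_S\del x|\le s$.

\begin{claim}\label{cl:full}
For each $S\subseteq X$ we have $|\cS(S,J_S)|=m$.
\end{claim}

\begin{proof}[Proof of claim]
We have $x\in\cR(S,J_S)$. However, $x\notin\cS(S,J_S)$, because
$|x\cap W(S)|<2\rho d<|x|$. If $|\cS(S,J_S)|<m$, then maximality gives
$x'\in\cS(S,J_S)$ with $|(x\cap x')\del J_S|>4s$. Each of $x$ and $x'$ misses
at most $s$ elements of $J_S$, so $|x\cap x'|>|J_S|+2s$. By
Lemma~\ref{lem:flexible}, some codeword $z$ of size at most $2D$ differs from
$x$ in at most $s$ coordinates of the support of $x'$. The set $J'=z\cap x'$
satisfies $|J'|>|J_S|+s$ and $|J'\del x|\le s$. So $J'\in\cJ(S)$, contrary to
the choice of $J_S$.
\end{proof}

Independently for each $S\subseteq X$, choose $x_S$ uniformly from
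$\cS(S,J_S)$, and then sample $y_S$ from $\pi_v$, where $v$ is the syndrome of
$x_S$. Let
$$U_S=x\cup J_S\cup\bigcup_{S'\subseteq X,\ S'\ne S}(x_{S'}\cup y_{S'}).$$
Then $U_S$ is independent of the pair $(x_S,y_S)$, and $|U_S\cup x_S|\le u$.

\begin{claim}\label{cl:generic}
With positive probability, the following hold for every $S\subseteq X$:
\begin{enumerate}
\item[(a)] $y_S$ does not touch $U_S\cup x_S$;
\item[(b)] $y_S\cap X=\emptyset$;
\item[(c)] $|(x_S\cap U_S)\del J_S|\le6s$; and
\item[(d)] if $z$ is a codeword of size at most $u$ such that $z\del U_S$ is
rigid and $|z\del(U_S\cup x_S)|\le s$, then $|z\del U_S|\le6s$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim]
Fix $S$ and condition on $U_S$. By the definition of flexibility, (a) fails
with probability at most $\epsilon$.

The set $H(x_S)$ is disjoint from $S$ and contained in $W(S)$, so it is
disjoint from $X$ by Claim~\ref{cl:free}. Hence (b) fails with probability at
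most $2k\epsilon$.

For each $x'\in\cS(S,J_S)$, use Lemma~\ref{lem:flexible} to choose a codeword
of size at most $2D$ that differs from $x'$ in at most $s$ coordinates of
$U_S$. Suppose that $x'$ violates (c), and that the codewords chosen for $x'$
and for another member $x''$ have the same trace on $U_S$. Then $x''$ contains
all but at most $2s$ elements of $(x'\cap U_S)\del J_S$, contrary
to~\eqref{eq:sunflower}. So, by (T), at most $\Lambda$ members violate (c). By
Claim~\ref{cl:full}, (c) fails with probability at most $\Lambda/m\le\epsilon$.

For a codeword $z$ of size at most $u$, the syndrome of $z\del U_S$ is
determined by $z[U_S]$. By (T) and Lemma~\ref{lem:rigid}, at most $\Lambda N$
rigid vectors have the form $z\del U_S$. Each of them is disjoint from $J_S$.
If one of them has size greater than $6s$, then, by~\eqref{eq:sunflower}, at
most one member of $\cS(S,J_S)$ contains all but at most $s$ of its elements.
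So (d) fails with probability at most $\Lambda N/m\le\epsilon$.

The total probability of failure is at most $2^k(2k+3)\epsilon<1$.
\end{proof}

Fix a choice as in Claim~\ref{cl:generic}. The vector $c_S=x_S-y_S$ is a
codeword. Since $S\subseteq x_S\subseteq W(S)$, Claim~\ref{cl:free} and (b)
give $c_S\cap X=S$.

Let $T$ be the union of the supports of $x$ and of all the vectors $x_S$ and
$y_S$. Then $|T|\le u$, and $T\subseteq U_S\cup x_S\cup y_S$ for each $S$. Let
$$P_S=x_S\del U_S\quad\mbox{and}\quad Q_S=y_S\del(U_S\cup x_S),$$
regarded as sets. The support of $x$ and all of the sets $P_S$ and $Q_S$ are
pairwise disjoint. Define weights on $T$ by
$$w(e)=\begin{cases}
1/|x|, & e\in x,\\
1/|x_S|, & e\in P_S,\\
1/|Q_S|, & e\in Q_S,\\
0, & \mbox{otherwise.}
\end{cases}$$
For $S'\ne S$ we have $c_S\subseteq U_{S'}$, so $c_S$ is disjoint from $P_{S'}$
and $Q_{S'}$. Hence $w(c_S)\le3$.

\begin{claim}
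The code $\cC|T$ has $w$-girth at least $\frac14$.
\end{claim}

\begin{proof}[Proof of claim]
Suppose that $z\in\cC|T$ is non-zero and $w(z)<\frac14$. Consider any
$S\subseteq X$. By (a), one of $z\cap Q_S$ and $Q_S\del z$ has size at most
$s$. Since $w(z)<\frac14$, the first is no larger than the second. Thus
$$|z\del(U_S\cup x_S)|=|z\cap Q_S|\le s.$$
Also $|z\cap P_S|<|x_S|/4$, so $|z\del U_S|<|x_S|/4+s\le|x_S|/2$. Therefore
every vector supported in $z\del U_S$ has size at most $|x_S|/2$ and has at
most $s\le\eta$ elements outside $x_S$. As $x_S$ is reduced, it follows that
$z\del U_S$ is rigid. So $|z\del U_S|\le6s$ by (d). Using (a) and (c), the
number of elements of $z\del x$ in $x_S\cup y_S$ is at most
$$|z\del U_S|+|y_S\cap U_S|+|(x_S\cap U_S)\del J_S|+|J_S\del x|\le14s.$$
Summing over $S$ gives $|z\del x|\le14\cdot2^ks=\eta$.

Now $z$ has a flexible syndrome, namely zero, and $|z|\ge d$. As $x$ is
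reduced, $|z|>|x|/2$. Hence $|z\cap x|>|x|/2-\eta\ge|x|/4$, contrary to
$w(z)<\frac14$.
\end{proof}

Apply Theorem~\ref{thm:traces} to $\cC|T$ and $w$, with $\frac14$ and $12$ in
the roles of $d$ and $\alpha$. It shows that the codewords $c_S$ have at most
$(k+1)^{12^\kappa}<2^k$ traces on $X$. But their $2^k$ traces are distinct, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fragments}]
Let $\cF$ consist of the sets of size at least $\rho d$ that have the form
$c\cap W(S)$, where $|S|\le k$ and $c$ is a codeword of size at most $D$. By
Lemmas~\ref{lem:reduced} and~\ref{lem:capture}, each non-zero codeword of size
at most $D$ contains a member of $\cF$. There are at most $(n+1)^k$ choices for
$S$. By Theorem~\ref{thm:traces}, each contributes at most
$(|W(S)|+1)^{\alpha^\kappa}$ sets, and this number is moderate.
\end{proof}

\section{Codewords of logarithmic weight}\label{sec:log}

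In this section and the next, $\ell$ denotes $\lceil\log_2n\rceil$. We assume
that $n$ is sufficiently large, since instances of bounded length can be solved
by exhaustive search. Let $a$ be a fixed positive integer; within this section
constants may also depend on $a$.

\medskip
{\it
\noindent
{\bf The $a$-Light Codeword Problem}\nopagebreak\\[1mm]
{\sc Instance:} A tame code $\cC\subseteq\bF^E$ of length $n$, and non-negative
integer weights $w$ for which $\cC$ has $w$-girth at least $\ell$.\\
{\sc Problem:} List the codewords of weight at most $a\ell$.
}
\medskip

We first dispose of the weights. We may assume that no weight exceeds
$a\ell+1$. Replace each coordinate $e$ by $w(e)$ copies of itself; when
$w(e)=0$ this contracts $e$. This map is injective on $\cC$, because the
$w$-girth is positive, and its image is tame. So we may assume that all weights
are $1$, provided that we allow the length to be as large as $n^2$.

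We use two standard tools. The first is due to Edmonds~\cite{Edmonds}. The
matroid of a code $\cC\subseteq\bF^E$ has $h$ pairwise disjoint cobases if and
only if $h\dim(\cC|X)\le|X|$ for all $X\subseteq E$; and in polynomial time one
can find such cobases or decide that there are none. (Packing bases to find a
small cocircuit is the method of Karger~\cite{Karger} and of~\cite{CXZ}.)

The second is due to Naor and Naor~\cite{NN}; see also~\cite{AGHP}. Given $n'$,
$k'$, and $\delta>0$, one can construct, in time polynomial in $n'$, $2^{k'}$,
and $1/\delta$, a list of strings in $\{0,1\}^{n'}$ in which each prescribed
pattern on $i\le k'$ coordinates occurs with frequency within $\delta$ of
$2^{-i}$. We need the following consequence.

\begin{lemma}\label{lem:hash}
Let $b$ and $\beta$ be positive constants. Given a set $E$ with $|E|\le n^2$,
we can construct, in time polynomial in $n$, a family $\cH$ of subsets of $E$
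with the following property. If $U\subseteq E$ has size at most $(a+1)\ell$,
and $\cF$ is a family of at most $n^b$ subsets of $E\del U$, each of size at
least $\beta\ell$, then some member of $\cH$ contains $U$ and contains no
member of $\cF$.
\end{lemma}

\begin{proof}
We may assume that the members of $\cF$ have size $\lceil\beta\ell\rceil$. Let
$j=\lceil(b+2)/\beta\rceil$ and assign $j$ bits to each element of $E$.
Construct a list as above with $k'=j((a+1)\ell+\lceil\beta\ell\rceil)$ and
$\delta=2^{-j(a+1)\ell}n^{-b-2}$. For each string, put into $\cH$ the set of
elements all of whose bits are zero. Let $\pi=2^{-j|U|}$. The fraction of
strings that give a suitable set is at least
$$\pi-\delta-n^b(\pi n^{-b-2}+\delta)\ge\pi(1-3n^{-2})>0.\qedhere$$
\end{proof}

Let $f$ be an integer bound on the dimension in Lemma~\ref{lem:dim} for
$\beta=a+1$. Let $\cH$ be the family given by Lemma~\ref{lem:hash} for
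$b=2K+1$ and $\beta=\rho/(f+1)$.

\medskip
{\it
\noindent
{\bf Deletion Algorithm}\nopagebreak\\[1mm]
{\sc Input:} A tame code $\cC$, with matroid $M$, of length at most $n^2$ and
girth at least $\ell$.\\[1mm]
{\sc Step 1.} For each intersection $Y$ of at most $6K$ members of $\cH$, and
each $Z\subseteq Y$ with $|Z|\le f$, look for $a\ell+1$ pairwise disjoint
cobases of $M|(Y\del Z)$.\\
{\sc Step 2.} Whenever they are found, output, for each of these cobases $B$,
the words of $\cC|(Y\del B)$ of size at most $a\ell$.
}
\medskip

In Step~2 the set $Y\del(Z\cup B)$ is independent, so $\cC|(Y\del B)$ has
dimension at most $f$. Hence the algorithm runs in polynomial time.

\begin{lemma}\label{lem:correct}
The Deletion Algorithm outputs each codeword $c$ of size at most $a\ell$.
\end{lemma}

\begin{proof}
Let $d_0=\ell/(f+1)$. Start with $U$ equal to the support of $c$. While $\cC/U$
has a non-zero word of size less than $d_0$, add its support to $U$. Each step
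increases $\dim(\cC|U)$. After $f+1$ steps we would have $|U|\le(a+1)\ell$ and
$\dim(\cC|U)>f$, contrary to Lemma~\ref{lem:dim}. So we end with a set
$U\supseteq c$ such that $|U|\le(a+1)\ell$, $\dim(\cC|U)\le f$, and $\cC/U$ has
girth at least $d_0$.

Let $\alpha=\ell^{1/(2K)}$ and $d_i=\alpha^id_0$. As $n$ is large, $\alpha\ge2$
and $d_0\ge1$. We claim that, for $0\le i\le6K$, there is an intersection $Y_i$
of at most $i$ members of $\cH$ such that $U\subseteq Y_i$ and $(\cC|Y_i)/U$
has girth at least $d_i$. Take $Y_0=E$. Given $Y_i$ with $i<6K$, apply
Theorem~\ref{thm:fragments} to $(\cC|Y_i)/U$ with $d=d_i$. Here
$D=d_{i+1}\le\ell^4$, so the resulting family $\cF$ has at most
$$n^{2K}\ell^{4\sqrt\ell}\le n^{2K+1}$$
members. Each is disjoint from $U$ and has size at least $\rho d_0$. Some
member of $\cH$ contains $U$ and no member of $\cF$, and its intersection with
$Y_i$ serves as $Y_{i+1}$. This proves the claim.

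Let $Y=Y_{6K}$, so that $(\cC|Y)/U$ has girth at least $\ell^3$. Choose
$Z\subseteq U$ with $|Z|\le f$ such that $U\del Z$ is independent. A non-zero
word of $\cC|(Y\del Z)$ is not contained in $U$, so it has size at least
$\ell^3$. By Lemma~\ref{lem:moore}, each $X\subseteq Y\del Z$ satisfies
$$\dim(\cC|X)\le\frac{4\lambda|X|\ln n}{\ell^3}\le\frac{|X|}{a\ell+1}.$$
So Step~1 succeeds for the pair $(Y,Z)$. One of the $a\ell+1$ cobases, say $B$,
is disjoint from $c$, and then $c\in\cC|(Y\del B)$.
\end{proof}

We have proved the following result.

\begin{theorem}\label{thm:light}
For each positive integer $a$, the $a$-Light Codeword Problem can be solved in
deterministic polynomial time.
\end{theorem}

\section{Splitting the ground set}\label{sec:split}

When the girth is large, we divide the coordinates into many parts, each of
which meets every non-zero codeword in at least $\ell$ elements. A short
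codeword will then have logarithmic weight in one of the parts.

\begin{theorem}\label{thm:split}
There are a positive integer $b$ and a deterministic polynomial-time algorithm
that, given a tame code $\cC\subseteq\bF^E$ of length $n$ and a positive
integer $h\le n$ such that $\cC$ has girth at least $bh\ell$, finds a partition
$(E_1,\ldots,E_h)$ of $E$ with $|x\cap E_j|\ge\ell$ for each non-zero
$x\in\cC$ and each $j$.
\end{theorem}

We use local search with an exponential potential. A {\em state} consists of a
partition $(E_1,\ldots,E_h)$ of $E$, in which parts may be empty, and a
function $g:E\to\mathbb Z_{\ge0}$. Let $w_j(e)=g(e)+1$ for $e\in E_j$, and let
$w_j(e)=g(e)$ otherwise. The {\em potential} of the state is
$$\Phi=\sum_{j=1}^h\ \sum_{x\in\cC,\ x\ne0}2^{-w_j(x)}.$$
A {\em move} reassigns one element to one of the $h$ parts, possibly its own.
A move at most doubles $\Phi$, and so does decreasing one value of $g$ by $1$.

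\subsection*{Estimating the potential}
Let $\mu$ be given by Theorem~\ref{thm:count} for the class of tame matroids,
and let $L=2\mu\ell$ and $\theta=2^{-L-1}$. Suppose that $w$ is an integer
weighting for which $\cC$ has $w$-girth at least $L$. For each integer
$i\ge L$, at most $n^{\mu i/L}\le2^{i/2}$ codewords have weight $i$, and hence
\begin{equation}\label{eq:tail}
\sum_{x\in\cC,\ w(x)\ge i}2^{-w(x)}\le4\cdot2^{-i/2}.
\end{equation}
Choose a constant integer $a\ge2\mu$ with
$4n2^{-a\ell/2}\le\theta/(16n^2)$. Let $\widetilde\Phi$ be the sum of those
terms of $\Phi$ that have $w_j(x)\le a\ell$.

\begin{lemma}\label{lem:estimate}
For a state with $\Phi\le2\theta$, we can compute $\widetilde\Phi$ in
polynomial time, and $0\le\Phi-\widetilde\Phi\le\theta/(16n^2)$.
\end{lemma}

\begin{proof}
Since $\Phi\le2^{-L}$, the code has $w_j$-girth at least $L\ge\ell$ for each
$j$. Now apply Theorem~\ref{thm:light} and~\eqref{eq:tail}.
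\end{proof}

Choose the constant $b\ge8\mu$ so that $(n^2+1)n^22^{-b\ell/8}\le\theta/8$.

\begin{lemma}\label{lem:move}
If $\cC$ has girth at least $bh\ell$ and $\Phi\ge\theta/4$, then some move
decreases $\Phi$ by at least $\theta/(8n^2)$.
\end{lemma}

\begin{proof}
The term of $\Phi$ indexed by $(j,x)$ is doubled by $(h-1)|x\cap E_j|$ moves,
is halved by $|x\del E_j|$ moves, and is unchanged by the others. So the sum,
over all $nh$ moves, of the change in $\Phi$ is at most
$$\sum_{j=1}^h\ \sum_{x\ne0}2^{-w_j(x)}\Bigl(h|x\cap E_j|-\tfrac12|x|\Bigr).$$
The factor in parentheses is always at most $n^2$. When
$|x\cap E_j|\le|x|/(4h)$, it is at most $-|x|/4\le-1$. Let $\Psi$ be the sum of
the terms of $\Phi$ with $|x\cap E_j|>|x|/(4h)$. By Theorem~\ref{thm:count},
for $i\ge bh\ell$ there are at most $2^{\mu i/(bh)}\le2^{i/(8h)}$ codewords of
size $i$. Hence
$$\Psi\le h\sum_{bh\ell\le i\le n}2^{i/(8h)}2^{-i/(4h)}\le n^22^{-b\ell/8}.$$
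So the sum of the changes is at most $-(\Phi-\Psi)+n^2\Psi\le-\theta/8$. The
result follows, as there are at most $n^2$ moves.
\end{proof}

\subsection*{The algorithm}
The function $g$ provides a starting state of small potential, and we remove it
one unit at a time.

\medskip
{\it
\noindent
{\bf Splitting Algorithm}\nopagebreak\\[1mm]
{\sc Input:} A code $\cC$ and an integer $h$ as in
Theorem~\ref{thm:split}.\\[1mm]
{\sc Step 1.} Take any partition, and set $g(e)=a\ell$ for all $e\in E$.\\
{\sc Step 2.} While $\widetilde\Phi>\theta/4$, make a move that minimizes the
resulting value of $\widetilde\Phi$.\\
{\sc Step 3.} If $g=0$, return the partition. Otherwise decrease a positive
value of $g$ by $1$ and go to Step~2.
}
\medskip

\begin{proof}[Proof of Theorem~\ref{thm:split}]
We show that $\Phi\le\theta$ throughout. This holds after Step~1
by~\eqref{eq:tail}. While it holds, Lemma~\ref{lem:estimate} applies to the
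current state and to each state one move away. By Lemmas~\ref{lem:estimate}
and~\ref{lem:move}, each move made in Step~2 decreases $\Phi$ by at least
$\theta/(16n^2)$. So Step~2 ends after at most $16n^2$ moves, and it ends with
$\Phi\le\theta/2$. Hence $\Phi\le\theta$ after Step~3.

The function $g$ is decreased $an\ell$ times, so the running time is
polynomial. At the end $g=0$ and $\Phi\le\theta$, so $|x\cap E_j|>L\ge\ell$ for
each non-zero codeword $x$ and each $j$.
\end{proof}

\section{Computing girth}\label{sec:girth}

It remains to assemble these algorithms.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cC$ be the kernel of $A$ and let $n$ be its length. We may assume that
$\cC\ne\{0\}$ and that $n$ is large. A heaviest element $e$ of a minimum-weight
circuit satisfies $w(e)\le d\le nw(e)$. So one of the numbers $2^iw(e)$, where
$e\in E$ and $0\le i\le\log_2n$, lies in the interval $(d/2,d]$. Suppose first
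that we know such a number $d'$.

Replace each coordinate $e$ by $\lceil n\min(w(e)/d',1)\rceil$ copies of
itself. This gives a tame code $\cC'$ whose words correspond to those of $\cC$.
Its length $n'$ lies between $n$ and $n^2$, and its girth is at least $n$. A
word of weight at most $\alpha d$ becomes a word of size at most
$(2\alpha+1)n$.

Let $\ell=\lceil\log_2n'\rceil$ and $h=\lfloor n/(b\ell)\rfloor$, so that
$h\ge n/(2b\ell)$. Apply Theorem~\ref{thm:split} to $\cC'$ to obtain
$(E_1,\ldots,E_h)$. A word of size at most $(2\alpha+1)n$ has at most
$2b(2\alpha+1)\ell$ elements in some part. For each $j$, give weight $1$ to the
elements of $E_j$ and weight $0$ to the others, and apply
Theorem~\ref{thm:light} with $a=2b(2\alpha+1)$. Together, the resulting lists
include every word of $\cC$ of weight at most $\alpha d$.

As we do not know $d'$, we try each candidate, abandoning any run that exceeds
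the time bound and keeping only those outputs that are codewords. The least
weight of a non-zero codeword found is $d$. Finally, we discard the codewords
of weight greater than $\alpha d$.
\end{proof}

\subsection*{Perturbations}
We obtain Theorem~\ref{thm:perturb} by applying Theorem~\ref{thm:main} in a
class that does not depend on $t$.

\begin{proof}[Proof of Theorem~\ref{thm:perturb}]
Choose $\tau$ so that the members of $\cM$ and their duals are tame. For girth,
let $\cC$ and $\cC'$ be the kernels of $A$ and $A+P$; for cogirth, let them be
the row spaces. In both cases $\cC$ is tame, $\cC_0=\cC\cap\cC'$ has
codimension at most $t$ in each of $\cC$ and $\cC'$, and we seek the girth of
$\cC'$. We may assume that $\cC'\ne\{0\}$. Let $B$ be a matrix with kernel
$\cC$.

Let $x$ be a smallest non-zero word of $\cC'$, and suppose first that we know
its size $d$. The words of $\cC$ of size less than $d/2$ lie in distinct cosets
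of $\cC_0$, so there are at most $q^t$ of them. Start with $Z=\emptyset$. While
$\cC|(E\del Z)$ has a non-zero word of size less than $d/2$, find one by
Theorem~\ref{thm:main} and add one of its elements to $Z$. We end with
$|Z|\le q^t$, and with $\cC|(E\del Z)$ having girth at least $d/2$.

The vector $Bx$ lies in the space $B\cC'$, which has dimension at most $t$. So
there are at most $q^{t+q^t}$ possibilities for the pair $(Bx,x[Z])$, and we
try each. The pair determines $v=B(x\del Z)$. Obtain $B'$ from $B$ by deleting
the columns in $Z$ and appending the column $-v$. Give the new element weight
$d/2$ and the others weight $1$. Then $M(B')$ has weighted girth at least
$d/2$, and $(x\del Z,1)$ is a word in the kernel of $B'$ of weight at most
$3d/2$.

Apart from the new element, each rank-$i$ minor of $M(B')$ is either a minor of
$M(B)$ or a projection of a minor of $M(B)$ of rank at most $i+1$. By~(G), its
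simplification has $O((i+1)^2)$ elements. So $M(B')$ has no
$\PG(\tau'-1,p)$-minor, for some $\tau'$ that depends only on $q$ and $\tau$.
We apply Theorem~\ref{thm:main}, with $\alpha=3$, to the class of
$\bF$-representable matroids with no such minor. Its list includes
$(x\del Z,1)$, from which we recover $x$.

As we do not know $d$, we try each $d\in\{1,\ldots,n\}$, abandoning a value if
$|Z|$ exceeds $q^t$. We return the least size of a recovered vector that is a
non-zero word of $\cC'$.
\end{proof}

\end{document}
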